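\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{thmE}{Theorem E}
\newtheorem*{thmM}{Theorem M}
\newtheorem*{thmL}{Theorem L}
\newtheorem{propAlpha}{Proposition}
\renewcommand{\thepropAlpha}{\Alph{propAlpha}}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Intervals in the spectrum]{Intervals in the Spectrum of the Multi-Frequency Almost Mathieu Operator}
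\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the discrete Schr\"odinger operator on $\Z$ with potential
$$
\sum_{j=1}^d 2\lambda_j\cos 2\pi(x_j+n\omega_j),\qquad d\ge2,\quad \lambda_j\neq0,
$$
and an arbitrary Diophantine vector $\omega$. We show that if $\max_j|\lambda_j|>1$, then the spectrum contains an interval at each of its two ends. Thus a second frequency, however weak, destroys the Cantor spectrum of the supercritical almost Mathieu operator. The result is non-perturbative. At the lower end it extends to all genuinely multi-frequency analytic potentials with non-positive Fourier coefficients, provided the Lyapunov exponent is positive there. We also show that at large coupling a trigonometric polynomial gives Cantor spectrum if and only if it depends on a single frequency. Both results come from an invariant of the level sets of the Dirichlet eigenvalues which vanishes in every gap.
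\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider the operators
\begin{equation}\label{eq:H}
[H(x)\varphi](n)=-\varphi(n-1)-\varphi(n+1)+\lambda V(x+n\omega)\varphi(n),\qquad n\in\Z,
\end{equation}
where $\lambda>0$, $x\in\T^d$, $d\ge2$, and $V(x)=\sum_k\hat V(k)e(k\cdot x)$ is real-analytic and non-constant. Here $e(t)=\exp(2\pi it)$. Throughout, $\omega$ is a fixed Diophantine vector:
\begin{equation}\label{eq:DC}
\|k\cdot\omega\|\ge a|k|^{-b},\qquad k\in\Z^d\setminus\{0\}.
\end{equation}
We write $\cS$ for the spectrum, which is the same for all $x$, and $L(E)$ for the Lyapunov exponent. We call $V$ \emph{genuinely multi-frequency} if the support of $\hat V$ does not lie on a line through the origin.

With one frequency, positivity of $L$ forces Cantor spectrum. Chulaevsky and Sinai \cite{ChuSin89} conjectured that this fails with two frequencies, and that the spectrum can even be an interval. For a given potential, intervals have so far been obtained by perturbation from $\lambda=\infty$. Our objective is to produce them from the positivity of $L$, with no largeness assumption.

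\begin{thmE}
Let $V$ be genuinely multi-frequency, with $\hat V(k)\le0$ for all $k\ne0$. Let $E_0=\min\cS$. If $L(E_0)>0$, then $[E_0,E_0+\eta]\subset\cS$ for some $\eta>0$.
\end{thmE}

The main example is the multi-frequency almost Mathieu operator,
\begin{equation}\label{eq:AMO}
\lambda V(x)=\sum_{j=1}^d2\lambda_j\cos2\pi x_j,\qquad \lambda_1\cdots\lambda_d\neq0 .
\end{equation}
By Herman's bound \cite{Her83}, here $L(E)\ge\log\max_j|\lambda_j|$ for all $E$.

\begin{thmM}
For the potential \eqref{eq:AMO} with $d\ge2$ and $\max_j|\lambda_j|>1$, and for every Diophantine $\omega$, there is $\eta>0$ such that
$$
[\min\cS,\min\cS+\eta]\cup[\max\cS-\eta,\max\cS]\subset\cS .
$$
In particular, $\cS$ is not a Cantor set.
\end{thmM}

\noindent\textbf{Remarks.} (1) Nothing is assumed about the size of the other couplings. For $d=1$ the conclusion is false, by the Ten Martini theorem of Avila and Jitomirskaya \cite{AviJit09}.

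(2) By Aubry duality, Theorem M also applies to the operator $\Delta+2\mu\cos2\pi(\theta+k\cdot\omega)$ on $\ell^2(\Z^d)$, for all $d\ge2$ and $0<|\mu|<1$.

(3) The number $\eta$ is not effective, and Theorems E and M say nothing about the middle of the spectrum.

\medskip
We recall what was known. For one frequency, Cantor spectrum in the regime $L>0$ was proved by Goldstein and Schlag \cite{GolSch11} for almost every $\omega$. Han, Schlag and Yang \cite{HanSchYan26} recently proved it for every Diophantine $\omega$; their paper also describes the work of Ge, Jitomirskaya and You on arbitrary irrational $\omega$. For several frequencies, Bourgain \cite{Bou02} studied the measure of the spectrum, and Goldstein, Schlag and Voda \cite{GolSchVod16} its homogeneity. Kr\"uger \cite{Kru12} found intervals for the skew-shift at large coupling.

The closest work is that of Goldstein, Schlag and Voda \cite{GolSchVod19}. For large $\lambda$ they show that $\cS$ is an interval when $V$ belongs to a generic class of Morse functions (see also \cite{Pia26}), and that $\cS$ begins with an interval when $V$ has a unique, non-degenerate minimum. Their inductive scheme is valid whenever $L>0$. It needs an initial piece of level set that is transversal to the translates of the others, and they supply this piece by taking $\lambda$ large.

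Our method also removes the genericity assumption at large coupling. Two regular points $x,x'$ of the level set $\{V=E\}$ are called \emph{opposite} if
$$
(V(x+h)-E)(V(x'+h)-E)\le0\quad\text{for all small }h .
$$
This means that a translation matches the level set near $x$ with the level set near $x'$ and exchanges its two sides. A value $E\in(\min V,\max V)$ is called \emph{balanced} if almost every regular point of $\{V=E\}$ has an opposite point, or if the critical points in $\{V=E\}$ form a set of dimension $d-1$.

\begin{thmL}
\textup{(a)} Let $\cK\subset(\min V,\max V)$ be a compact set containing no balanced value. Then $\lambda\cK\subset\cS$ for all $\lambda\ge\lambda_0(V,\omega,\cK)$.

\textup{(b)} A genuinely multi-frequency trigonometric polynomial has only finitely many balanced values.

\textup{(c)} Let $V$ be a non-constant trigonometric polynomial and $\lambda\ge\lambda_0(V,\omega)$. Then $\cS$ is a Cantor set if and only if $V$ is not genuinely multi-frequency.
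\end{thmL}

The ``if'' part of (c) is the theorem of \cite{HanSchYan26}. The following questions remain open.

\medskip
\underline{Problem 1.} In Theorem M, is $\cS$ the closure of its interior?

\smallskip
\underline{Problem 2.} Does Theorem E hold for trigonometric polynomials without the sign condition?

\subsection{Description of the Method}

We build on the proof of homogeneity of the spectrum by Damanik, Goldstein, Schlag and Voda \cite{DGSV}, which develops an idea from \cite{Bou02}. There, one follows the graphs of the Dirichlet eigenvalues from scale to scale. The large deviation and Wegner estimates make the change at each scale extremely small, while its semi-algebraic complexity is only polynomial. The losses are therefore summable, and neither localization nor elimination of frequencies is needed. However, a small set of energies is lost at every scale, so this argument cannot give an interval.

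We apply the same summation to a quantity for which no energy is lost. The steps are as follows.

\begin{itemize}
\item The number of Dirichlet eigenvalues below $E$ gained by adding one site is a function on $\T^d$. It stabilizes to a limit $\xi_E$, for \emph{every} $E$ with $L(E)>0$.
\item We integrate a function of the slope and curvature over the hypersurface where $\xi_E$ jumps, with the sign of the jump. The two sides of a thin set nearly cancel, so this integral $\Phi(\xi_E)$ stabilizes too.
\item In a gap, $\xi_E$ is a coboundary up to flat pieces, and $\Phi(\xi_E)=0$.
\item Just above $E_0$, the function $\xi_E$ can be cut and translated into the indicator of a small, nearly ellipsoidal set. If $d\ge2$, then $\Phi$ does not vanish on an ellipsoid.
\end{itemize}

The functional $\Phi$ is a curved analogue of Hadwiger's invariants of translational equidecomposability \cite{Had57}. Grepstad and Lev \cite{GreLev15} used such invariants for bounded remainder sets. That the obstruction to intervals is a matching of level sets by translations is an insight of \cite{GolSchVod19}.

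The last step requires a localized, non-degenerate ground state. We obtain it from the classical diamagnetic inequality and ground state representation for the Fourier transform of $H$. The point is that a single resonance with the ground state would create too many states of low energy.

\section{Dirichlet Determinants and the Wegner Estimate}

For an interval $\Lambda\subset\Z$, let $H_\Lambda(x)$ be the restriction of $H(x)$ to $\Lambda$, and put
$$
f_\Lambda=\det(H_\Lambda(x)-E),\qquad G_\Lambda=(H_\Lambda(x)-E)^{-1},\qquad f_\emptyset=1 .
$$
Let $\cN_\Lambda(x)$ be the number of eigenvalues of $H_\Lambda(x)$ below $E$. Shifting $\Lambda$ by $m$ is the same as shifting $x$ by $m\omega$. Since the transfer matrices have determinant one,
\begin{equation}\label{eq:det}
f_{[0,n]}f_{[1,n+1]}-f_{[0,n+1]}f_{[1,n]}=1,\qquad n\ge0 .
\end{equation}
For $\Lambda=[p,q]$ and any sequence $u$ we have the Poisson formula
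\begin{equation}\label{eq:Poisson}
u|_\Lambda=G_\Lambda\bigl[((H-E)u)|_\Lambda+u(p-1)\delta_p+u(q+1)\delta_q\bigr].
\end{equation}

We quote three known results. The first consists of Bernstein's approximation theorem and the {\L}ojasiewicz inequality; for the latter see \cite[Sec.~11]{GolSch01}.

\begin{propAlpha}\label{prop:analytic}
Let $W$ be non-constant and real-analytic near $[0,1]^d$. There are polynomials $P_n$ of degree at most $Cn^2$ such that, on $[0,1]^d$, $|W-P_n|\le e^{-n^2}$ and $\|W-P_n\|_{C^k}\le C_ke^{-n^2}$. Moreover, there is $\alpha>0$ such that $\mes\{x\in[0,1]^d:|W-E|\le s\}\le Cs^\alpha$ for all $E\in\R$ and $s>0$.
\end{propAlpha}

The second is the large deviation estimate for the determinants, combined with the uniform upper bound and Cramer's rule. See \cite{GolSchVod16}, and \cite[Sec.~2]{GolSchVod19} for the dependence on $\lambda$. The statements about $L$ are in \cite{Bou05b}.

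\begin{propAlpha}\label{prop:ldt}
The function $L$ is continuous. Let $L\ge\gamma>0$ on a compact interval $\cI$. There are $\sigma>0$ and $n_0$ such that, for $E\in\cI$ and $n\ge n_0$,
$$
|f_{[1,n]}|\ge e^{\gamma n/2},\qquad |G_{[1,n]}(j,k)|\le\exp\bigl(-\gamma|j-k|/2+n^{1-\sigma}\bigr)
$$
outside a set of phases of measure at most $\exp(-n^\sigma)$. For $\lambda\ge\lambda_0(V,\omega)$ one has $L\ge\frac12\log\lambda$ at all energies. In that case, for $\cI=\lambda V(\T^d)$ and $\gamma=1$, one can take $n_0=(\log\lambda)^C$, with $\sigma$ and $C$ independent of $\lambda$.
\end{propAlpha}

\begin{propAlpha}[{\cite[Cor.~9.7]{Bou05}}]\label{prop:sublinear}
There are $\delta,C>0$, depending on $\omega$, with the following property. If $X\subset[0,1]^d$ is semi-algebraic of degree $B$ and $N$ is large, with $B^C\le N<1/\mes X$, then for every $x$ at most $N^{1-\delta}$ of the points $x+n\omega$ \textup{(mod $\Z^d$)}, $1\le n\le N$, lie in $X$.
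\end{propAlpha}

We work in one of two settings.
\begin{itemize}
\item[(I)] $\lambda$ is fixed, and $E$ lies in a compact interval on which $L\ge\gamma>0$.
\item[(II)] $\lambda\ge\lambda_0(V,\omega)$ and $E\in\lambda V(\T^d)$.
\end{itemize}
The positive constants $C,c,\sigma$ may change from line to line. They never depend on $E$, and in setting (II) they do not depend on $\lambda$.

\begin{lemma}\label{lem:Wegner}
Let $X_n$ be the set of $x$ for which
$$
|f_{[1,n]}|\le1\quad\text{or}\quad \dist(E,\spec H_{[1,n]}(x))\le\lambda e^{-n^2}.
$$
Then $\mes X_n\le C\exp(-n^\sigma)$. In setting \textup{(II)} we also have $\mes\{|f_{[1,n]}|\le1\}\le Cn\lambda^{-\alpha}$.
\end{lemma}

\begin{proof}
Let $n$ be large, with $n\ge(\log\lambda)^C$ in setting (II). Then the second condition implies the first, because all eigenvalues lie within $C(1+\lambda)$ of $E$. So Proposition~\ref{prop:ldt} applies.

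If $|\lambda V(x+j\omega)-E|>3+s$ for $1\le j\le n$, then all eigenvalues are farther than $1+s$ from $E$. By Proposition~\ref{prop:analytic}, this gives the last claim and the bound $\mes X_n\le Cn(\lambda^{-1}+e^{-n^2})^\alpha$. The latter suffices for $n\le(\log\lambda)^C$.
\end{proof}

We identify $\T^d$ with $[0,1)^d$. A \emph{step function of complexity $B$} is a function $g:\T^d\to\Z$ with $|g|\le B$ whose value is determined by the signs of at most $B$ polynomials of degree at most $B$. Under sums, complexities add. A translation multiplies the complexity by at most a constant.

We call $g:\T^d\to\Z$ \emph{tame} if there are constants $K,\sigma>0$ and step functions $g_n$ of complexity $Kn^K$ such that
\begin{equation}\label{eq:tame}
\mes\{g\neq g_n\}\le K\exp(-n^\sigma),\qquad n\ge1 .
\end{equation}
By Proposition~\ref{prop:analytic}, $\one_{\{W<E\}}$ is tame, with constants independent of $E$.

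Our basic object is
$$
\xi_n=\cN_{[0,n]}-\cN_{[1,n]},\qquad n\ge0 .
$$
By interlacing, $\xi_n\in\{0,1\}$. If $f_{[0,n]}f_{[1,n]}\ne0$, then $\xi_n=1$ exactly when this product is negative.

\begin{proposition}\label{prop:stab}
The functions $\xi_n$ converge almost everywhere to a function $\xi_E$, and
$\mes\{\xi_n\ne\xi_E\}\le C\exp(-n^\sigma)$.
The function $\xi_E$ is tame, with constants that are uniform in each setting. In setting \textup{(II)},
\begin{equation}\label{eq:large}
\mes\{\xi_E\neq\one_{\{\lambda V<E\}}\}\to0\quad\text{as }\lambda\to\infty,\text{ uniformly in }E .
\end{equation}
\end{proposition}

\begin{proof}
If $|f_{[0,n]}f_{[1,n+1]}|>1$, the two products in \eqref{eq:det} are non-zero and have the same sign. Then $\xi_n=\xi_{n+1}$. Hence
$$
\mes\{\xi_n\ne\xi_{n+1}\}\le2\mes\{|f_{[1,n+1]}|\le1\}.
$$
Summing with Lemma~\ref{lem:Wegner} gives the convergence. Since $\xi_0=\one_{\{\lambda V<E\}}$, it also gives \eqref{eq:large}.

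Define $\tilde\xi_n$ in the same way as $\xi_n$, but with $V$ replaced by the periodic extension of the polynomial $P_{n+1}$ from Proposition~\ref{prop:analytic}. The eigenvalues move by at most $\lambda e^{-(n+1)^2}$. So $\tilde\xi_n(x)=\xi_n(x)$ unless $x-\omega\in X_{n+1}$ or $x\in X_n$. The cube splits into at most $(n+2)^d$ boxes on which the new matrix entries are polynomials in $x$. By Descartes' rule, the number of negative eigenvalues of a symmetric matrix is determined by the signs of the coefficients of its characteristic polynomial. Thus $\tilde\xi_n$ is a step function of complexity $Cn^C$.
\end{proof}

In setting (I), fix $x$ and $E$. We call a site $m$ \emph{$\ell$-regular} if $G=G_{[m-\ell,m+\ell]}$ satisfies
$$
\|G\|\le e^{\gamma\ell/20},\qquad |G(j,m\pm\ell)|\le e^{-\gamma\ell/4}\quad\text{for } j=m,m+1 .
$$

\begin{lemma}\label{lem:regular}
If $\ell$ is large and $\ell^C\le N\le\exp(\ell^\sigma)$, then among any $N$ consecutive sites at most $N^{1-\delta}$ fail to be $\ell$-regular.
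\end{lemma}

\begin{proof}
Replace $V$ by $P_\ell$, use the Hilbert--Schmidt norm of $G$, and strengthen the bounds by a factor $2$. The phases at which the site $0$ violates these bounds form a semi-algebraic set $X$ of degree $\ell^C$. By the resolvent identity, $X$ contains every phase at which $0$ is not $\ell$-regular, and $X$ lies in a translate of the exceptional set of Proposition~\ref{prop:ldt} for $n=2\ell+1$. Now apply Proposition~\ref{prop:sublinear}.
\end{proof}

\section{A Criterion for the Spectrum}

Write $x=(y,t)$ with $y\in[0,1)^{d-1}$; any coordinate may play the role of $t$. Fix $k\ge1$. For a function $\phi(y)$ let
$$
J\phi=(\partial^\beta\phi)_{1\le|\beta|\le k}.
$$
Note that the value of $\phi$ itself is not included. Let $F$ be a bounded Lipschitz function of $J\phi$, and let $\|F\|$ be the sum of its supremum norm and its Lipschitz constant.

Let $g$ be a step function. Near almost every $y$, the jumps of $g(y,\cdot)$ on the circle occur along finitely many analytic graphs $t=\phi_i(y)$ and have constant sizes $s_i=g(y,\phi_i+0)-g(y,\phi_i-0)$. We define
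$$
\Phi_F(g)=\int\sum_is_i\,F(J\phi_i(y))\,dy .
$$
Clearly $\Phi_F$ is additive in $g$ and invariant under all translations of $\T^d$. It vanishes on the indicator of a box with sides parallel to the axes.

\begin{lemma}\label{lem:thin}
If $g$ is a step function of complexity $B\ge 2$, then
$$
|\Phi_F(g)|\le B^C\|F\|\,(\mes\{g\ne0\})^{2^{-k}},\qquad C=C(d,k).
$$
\end{lemma}

\begin{proof}
In a fixed number of variables, cylindrical decomposition and quantifier elimination have polynomial complexity \cite[Ch.~11,~14]{BasPolRoy06}. Up to a null set, the cube is therefore a union of at most $B^C$ cells
$$
\{y\in D,\ \phi^-(y)<t<\phi^+(y)\},
$$
each semi-algebraic of degree $B^C$, on which $g$ is constant. A cell on which $g=g_0$ contributes
$$
g_0\int_D\bigl(F(J\phi^-)-F(J\phi^+)\bigr)\,dy
$$
to $\Phi_F(g)$. Put $u=\phi^+-\phi^-$ and $I(v)=\int_D\min(1,|v|)\,dy$. The contribution is at most $CB\|F\|\sum_{1\le|\beta|\le k}I(\partial^\beta u)$, and $I(u)$ is at most the volume of the cell.

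Let $v=\partial^\beta u$ with $|\beta|<k$. This is a semi-algebraic function of degree $B^C$. So almost every line parallel to the $y_j$-axis meets $D$ in at most $B^C$ intervals on which $v$ is smooth and monotone. For $0<s\le1$ it follows that
$$
I(\partial_jv)\le\mes\{|v|>s\}+\int_{\{|v|\le s\}}|\partial_jv|\,dy\le\frac{I(v)}{s}+B^Cs .
$$
Taking $s=I(v)^{1/2}$ gives $I(\partial_jv)\le B^CI(v)^{1/2}$. Iterate this at most $k$ times and sum over the cells with $g_0\neq0$.
\end{proof}

\begin{lemma}\label{lem:extend}
If $g$ is tame, then $\Phi_F(g):=\lim\Phi_F(g_n)$ exists and does not depend on the choice of the $g_n$ in \eqref{eq:tame}. This extension is additive and translation invariant. For tame $g$ and $h$,
\begin{equation}\label{eq:cont}
\begin{aligned}
|\Phi_F(g)-\Phi_F(g_n)|&\le C\|F\|\exp(-cn^\sigma),\\
|\Phi_F(g)-\Phi_F(h)|&\le C\|F\|(\mes\{g\ne h\})^c,
\end{aligned}
\end{equation}
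where $C,c$ depend only on $d$, $k$ and the constants in \eqref{eq:tame}.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:thin}, $|\Phi_F(g_{n+1}-g_n)|\le Cn^C\|F\|\exp(-2^{-k}n^\sigma)$. This gives the limit and the first bound. The same estimate for the difference of two approximating sequences gives independence of the choice, and hence additivity and invariance. For the second bound, put $\vartheta=\mes\{g\ne h\}$, which we may assume positive and small. Take $n=\lceil|\log\vartheta|^{1/\sigma}\rceil$, and use the first bound together with Lemma~\ref{lem:thin} for $g_n-h_n$.
\end{proof}

We can now state the criterion.

\begin{proposition}\label{prop:criterion}
In either setting, if $\Phi_F(\xi_E)\neq0$ for some $F$, then $E\in\cS$.
\end{proposition}

\begin{proof}
Suppose $E\notin\cS$. Then $G=(H(x)-E)^{-1}$ is analytic in $x$. The equation $H(x)u=Eu$ has a non-zero solution that is square summable at $+\infty$, unique up to a factor. Put $s(x)=u(-1)/u(0)\in\R\cup\{\infty\}$. The vectors $(G(-1,m),G(0,m))$, $m=-1,-2$, are multiples of $(u(-1),u(0))$. If the first one is zero, then $G(-1,-2)=G(-2,-1)=-1$. Hence $s$ is an analytic map from $\T^d$ to the projective line. It satisfies
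\begin{equation}\label{eq:Riccati}
s(x)=\lambda V(x)-E-1/s(x+\omega).
\end{equation}
In particular, $s$ is not identically $0$ or $\infty$, so it takes these values only on a null set.

The solution with $\varphi(n+1)=0$, $\varphi(n)=1$ has $\varphi(-1)=f_{[0,n]}$ and $\varphi(0)=f_{[1,n]}$. By constancy of the Wronskian,
$$
|f_{[0,n]}u(0)-f_{[1,n]}u(-1)|=|u(n+1)|\to0 .
$$
For almost every $x$ we have $|f_{[1,n]}|>1$ for large $n$, by Lemma~\ref{lem:Wegner}. Hence $f_{[0,n]}/f_{[1,n]}\to s$, and $\xi_E=\one_{\{s<0\}}$ almost everywhere.

Write $s=\cot\pi\theta$ with $\theta:\T^d\to\R/\Z$ analytic, and let $\{\cdot\}\in[0,1)$ denote the fractional part. Then $\{\theta+\frac12\}=\{\theta\}+\frac12-\xi_E$ almost everywhere. By \eqref{eq:Riccati}, the cotangents of $\pi\theta(x)$ and $\pi(\theta(x+\omega)+\frac12)$ differ by $\lambda V(x)-E$. Therefore
$$
\varrho(x)=\{\theta(x)\}-\{\theta(x+\omega)+\tfrac12\}
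$$
is continuous on $\T^d$. Indeed, the two terms can jump only where both cotangents are infinite, and $\varrho$ tends to zero there.

Let $\tilde\theta$ be an analytic lift of $\theta$ on $[0,1)^d$ and let $\kappa=\lfloor\tilde\theta\rfloor$. Extend both periodically. By Proposition~\ref{prop:analytic}, $\kappa$ is tame. Almost everywhere,
$$
\xi_E(x+\omega)+\kappa(x+\omega)-\kappa(x)=\varrho(x)+\tilde\theta(x+\omega)-\tilde\theta(x)+\tfrac12 .
$$
The left side is an integer. The right side is continuous on each of $2^d$ open boxes that cover the cube up to a null set. So it is constant on each box, and $\Phi_F$ vanishes on it. By additivity and translation invariance, $\Phi_F(\xi_E)=0$.
\end{proof}

\section{The Ground State}\label{sec:ground}

In this section we assume the hypotheses of Theorem E. We may take $\lambda=1$ and $\hat V(0)=0$. We may also assume that the support of $\hat V$ generates $\Z^d$. Indeed, let the rows of $A$ be a basis of the group it generates. Then $V(x)=V_1(Ax)$, where $V_1$ is a function of at least two variables, and the pair $(V_1,A\omega)$ satisfies the hypotheses with the same $\cS$ and $L$. By Proposition~\ref{prop:ldt}, we are in setting (I) on a neighborhood of $E_0$.

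Put $w_k=-\hat V(k)=w_{-k}\ge0$ and $\hat f(\theta)=\sum_nf(n)e(n\theta)$. Under the Fourier transform, $H(x)$ becomes
\begin{equation}\label{eq:dual}
[\hat H(x)u](\theta)=-2\cos(2\pi\theta)u(\theta)-\sum_kw_ke(k\cdot x)u(\theta+k\cdot\omega).
\end{equation}

\begin{lemma}\label{lem:psi}
The equation $H(0)\psi=E_0\psi$ has a real positive-definite solution with $\psi(0)=1$. In particular, $\psi$ is even and $|\psi|\le1$.
\end{lemma}

\begin{proof}
For $E<E_0$ and a large constant $M$,
$$
G_x:=(H(x)-E)^{-1}=\sum_{j\ge0}(M-E)^{-j-1}(M-H(x))^j .
$$
This shows that all entries of $G_x$ are positive. By \eqref{eq:dual}, $|(M-\hat H(x))u|\le(M-\hat H(0))|u|$ pointwise. Hence $G_0(\cdot,0)$ has a non-negative Fourier transform, and $G_x(0,0)\le G_0(0,0)$ for all $x$. In particular, $G_0(n,n)\le G_0(0,0)$.

We claim that $G_0(0,0)\to\infty$ as $E\uparrow E_0$. For $m\le n$ we have $G_0(m,n)=u_-(m)u_+(n)/W$. Here $u_\pm$ are the positive solutions decaying at $\pm\infty$, and $W=u_-(n+1)u_+(n)-u_-(n)u_+(n+1)$. Positivity gives $u_-(n+1)\le Cu_-(n)$. With $R_n=u_+(n)/u_-(n)$,
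$$
1-\frac{R_{n+1}}{R_n}=\frac{W}{u_-(n+1)u_+(n)}\ge\frac{1}{CG_0(0,0)},\qquad G_0(m,n)^2\le G_0(0,0)^2\frac{R_n}{R_m}.
$$
If $G_0(0,0)$ stayed bounded, the entries of $G_0$ would decay exponentially, uniformly in $E$. Then $\|G_0\|$ would stay bounded, contradicting $E_0\in\cS$. Since $G_0(0,0)$ increases with $E$, the claim follows. Any pointwise limit point of $G_0(\cdot,0)/G_0(0,0)$ is the required solution.
\end{proof}

The next lemma rules out resonances with $\psi$.

\begin{lemma}\label{lem:decay}
$|\psi(n)|\le C\exp(-|n|^\sigma)$ for some $\sigma>0$.
\end{lemma}

\begin{proof}
Let $n$ be large and $\ell=\lfloor n^\tau\rfloor$. Here $\tau>0$ is so small that Lemma~\ref{lem:regular} applies with $N=\lfloor n/4\rfloor$. Regularity refers to $x=0$, $E=E_0$. We assume $|\psi(n)|\ge e^{-\gamma\ell/8}$ and derive a contradiction.

Choose $\ell$-regular sites $m_1\in[n/2,n)$ and $m_2\in(n,2n)$. By \eqref{eq:Poisson}, $|\psi|\le2e^{-\gamma\ell/4}$ at the sites $m_i$ and $m_i+1$. Let $f$ be the normalized restriction of $\psi$ to $[m_1+1,m_2]$, and put $\mathfrak q(u)=\langle u,(\hat H(0)-E_0)u\rangle\ge0$. Only boundary terms contribute to $\mathfrak q(\hat f)$, so
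$$
\mathfrak q(\hat f)\le8e^{-\gamma\ell/4}.
$$

Write $\hat f=|\hat f|e^{i\phi}$ off the finite zero set of $\hat f$, and put
$$
u_j=|\hat f|e^{ij\phi},\qquad 1\le j\le M:=\lceil n^{3/\delta}\rceil .
$$
By \eqref{eq:dual},
$$
\mathfrak q(u_j)=\mathfrak q(|\hat f|)+\sum_kw_k\int|\hat f(\theta)\hat f(\theta+k\cdot\omega)|\bigl(1-\cos j(\phi(\theta+k\cdot\omega)-\phi(\theta))\bigr)\,d\theta .
$$
Since $\mathfrak q(|\hat f|)\ge0$ and $1-\cos jt\le j^2(1-\cos t)$, we get $\mathfrak q(u_j)\le j^2\mathfrak q(\hat f)$. Hence $\|(\hat H(0)-E_0)u_j\|\le CMe^{-\gamma\ell/8}$. By \eqref{eq:Poisson}, the Fourier coefficient of $u_j$ at any $\ell$-regular site is at most $CMe^{-\gamma\ell/20}$.

Moreover, $u_j$ is continuous and piecewise smooth, with $|u_j'|\le j|\hat f'|$. So $\|u_j'\|\le4\pi Mn$, and the Fourier modes with $|m|>30Mn$ carry norm at most $1/15$. Let $\Pi$ be the projection onto the modes $|m|\le30Mn$ that are not $\ell$-regular. For large $n$, Lemma~\ref{lem:regular} and the preceding bounds give
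\begin{equation}\label{eq:rank}
\|(1-\Pi)u_j\|\le1/12,\qquad\rank\Pi\le C(Mn)^{1-\delta}.
\end{equation}

We now show that the $u_j$ do not fit into such a small space. Let $Y=\{\theta:\phi'(\theta)\ge n\}$ and $v_j=\one_Yu_j$. Since $f$ is supported in $[n/2,2n]$,
$$
\pi n\le2\pi\sum_mm f(m)^2=\int|\hat f|^2\phi'\,d\theta\le n+\|\one_Y\hat f\|\,\|\hat f'\|\le n+4\pi n\|\one_Y\hat f\| .
$$
Thus $\|v_j\|\ge1/6$. From $\|v_j\|^2=\langle v_j,u_j\rangle\le\|\Pi v_j\|+\|v_j\|/12$ we get $\|\Pi v_j\|\ge1/72$.

For every real $s$, the function $\operatorname{Im}(e^{-is}\hat f)$ is a non-zero trigonometric polynomial of degree at most $2n$. So $e^{i\phi}$ takes each value at most $4n$ times. Also $|\hat f|^2\le2n$. Changing variables from $\theta$ to $\phi$ on $Y$, we find
$$
\Bigl\|\sum_jc_jv_j\Bigr\|^2\le2\int_Y\Bigl|\sum_jc_je^{ij\phi}\Bigr|^2\phi'\,d\theta\le16\pi n\sum_j|c_j|^2 .
$$
Consequently
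$$
M/72^2\le\sum_j\|\Pi v_j\|^2\le16\pi n\rank\Pi .
$$
With \eqref{eq:rank} this gives $M^\delta\le Cn^2$, contrary to the choice of $M$.
\end{proof}

\begin{lemma}\label{lem:form}
The function $\hat\psi$ is smooth and strictly positive. For all $x\in\T^d$ and $g\in\ell^2(\Z)$,
$$
\langle\psi*g,(H(x)-E_0)(\psi*g)\rangle\ge c\sum_n\|x+n\omega\|^2|g(n)|^2 .
$$
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:psi} and \ref{lem:decay}, $\hat\psi$ is smooth and non-negative, and
$$
(-2\cos2\pi\theta-E_0)\hat\psi(\theta)=\sum_kw_k\hat\psi(\theta+k\cdot\omega).
$$
So the zero set of $\hat\psi$ is invariant under the shifts by $k\cdot\omega$ with $w_k>0$. A non-empty zero set would be dense, so $\hat\psi>0$. By the same equation, the left side of the asserted inequality equals
$$
\frac12\sum_kw_k\int\hat\psi(\theta)\hat\psi(\theta+k\cdot\omega)\bigl|e(k\cdot x)\hat g(\theta+k\cdot\omega)-\hat g(\theta)\bigr|^2d\theta .
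$$
By Parseval's identity this is at least $c\sum_n|g(n)|^2\sum_kw_k|e(k\cdot(x+n\omega))-1|^2$. Finitely many $k$ with $w_k>0$ generate $\Z^d$, so the inner sum is at least $c\|x+n\omega\|^2$.
\end{proof}

\begin{lemma}\label{lem:low}
Let $\ell$ be large, $\rho=\ell^{-b-1}$, $x\in\T^d$, and let $\Lambda$ be an interval with $|\Lambda|\le3\ell$. Then $H_\Lambda(x)$ has at most one eigenvalue $E'\le E_0+\rho^3$. If there is one, then $\|x+n_0\omega\|^2\le C(E'-E_0)$ for some $n_0\in\Lambda$.
\end{lemma}

\begin{proof}
Let $f$ be a normalized eigenvector for such an $E'$, extended by zero. Write $f=\psi*g$, where $\hat g=\hat f/\hat\psi$. Then $\|g\|\ge c$. Since $1/\hat\psi$ is smooth, the sites farther than $\ell$ from $\Lambda$ carry mass $o(1)$ of $g$, as $\ell\to\infty$. By Lemma~\ref{lem:form}, the sites with $\|x+n\omega\|\ge\rho$ carry mass $O(\rho)$.

By \eqref{eq:DC}, at most one site is left. So exactly one site $n_0$ is left, and it depends only on $x$ and $\Lambda$. Thus $|g(n_0)|\ge c$ and
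$$
\|f-g(n_0)\psi(\cdot-n_0)\|=o(1).
$$
Two orthonormal vectors cannot both be of this form. Since $\psi(0)=1$, we have $f(n_0)\ne0$, so $n_0\in\Lambda$. The bound on $\|x+n_0\omega\|$ follows from Lemma~\ref{lem:form}.
\end{proof}

\section{Proofs of Theorems E, M and L}

\begin{proof}[Proof of Theorem E]
We keep the normalizations of Section~\ref{sec:ground}. Fix $\sigma$ for which Proposition~\ref{prop:stab} and Lemma~\ref{lem:decay} hold. Let
$$
E=E_0+r^2,\qquad \ell=\lceil|\log r|^{2/\sigma}\rceil,
$$
where $r>0$ is small. Then $\exp(-c\ell^\sigma)$ is smaller than any power of $r$, while $\ell^C$ is a power of $|\log r|$. We show that $E\in\cS$.

Let $Q$ be the cube of side $R=Kr$ centered at $0$, where $K$ is a large constant. By \eqref{eq:DC}, the cubes $Q-n\omega$, $|n|\le\ell$, are disjoint. By Lemma~\ref{lem:low}, for $|\Lambda|\le3\ell$,
\begin{equation}\label{eq:support}
\cN_\Lambda\le1,\qquad \cN_\Lambda=0\quad\text{outside }\bigcup_{n\in\Lambda}(Q-n\omega).
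\end{equation}

First we describe $\cN_{[-\ell,\ell]}$ on $Q$. Let $E_0+\mu(x)$ be the lowest eigenvalue of $H_{[-\ell,\ell]}(x)$, so that $\mu\ge0$. Testing with the restriction of $\psi$ gives $\mu(0)\le r^{10}$. By Lemma~\ref{lem:low}, for $|x|\le c\rho^3$ this eigenvalue is at distance at least $\rho^3/2$ from the others. There $\mu$ is analytic, and its third derivatives are bounded by $\ell^C$.

Also, $\mu$ is a minimum of functions with uniformly bounded Hessians, so its Hessian is bounded above by $C$. Together with $\mu\ge0$, this gives $|\nabla\mu(0)|\le Cr^5$. Hence
$$
\mu(x)=q(x)+O(\ell^Cr^3),\qquad x\in Q,
$$
where $q$ is a quadratic form with $q(x)\le C|x|^2$. Lemma~\ref{lem:low}, in which $n_0=0$ by \eqref{eq:DC}, gives $\mu(x)\ge c|x|^2$ on $Q$. Therefore $q(x)\ge c|x|^2/2$. These constants do not depend on $K$. So we may assume that the ellipsoid $\cE=\{q<r^2\}$ lies in $Q$, and then
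\begin{equation}\label{eq:ellipsoid}
\mes\{x\in Q:\cN_{[-\ell,\ell]}(x)\neq\one_\cE(x)\}\le\ell^Cr^{d+1}.
\end{equation}

Next we assemble $\cE$ from pieces of $\xi_E$. Let $\tilde\xi$ be a step function of complexity $\ell^C$ with $\mes\{\tilde\xi\ne\xi_E\}\le C\exp(-\ell^\sigma)$, and put
$$
h(x)=\one_Q(x)\sum_{n=0}^\ell\tilde\xi(x-n\omega).
$$
For $x\in Q$ we have $\cN_{[1,\ell]}(x)=0$ by \eqref{eq:support}, and so
$$
\sum_{n=0}^\ell\xi_{\ell+n}(x-n\omega)=\sum_{n=0}^\ell\bigl(\cN_{[-n,\ell]}(x)-\cN_{[1-n,\ell]}(x)\bigr)=\cN_{[-\ell,\ell]}(x).
$$
By Proposition~\ref{prop:stab} and \eqref{eq:ellipsoid}, $h-\one_\cE$ is a step function of complexity $\ell^C$, supported on a subset of $Q$ of measure at most $\ell^Cr^{d+1}$.

Now take $k=2$ and
$$
F(J\phi)=\max\bigl(-1,\min(1,R\,\partial_1^2\phi)\bigr).
$$
This is where we need $d\ge2$. The lower boundary of $\cE$ satisfies $\partial_1^2\phi\ge c/r$, and the upper boundary satisfies $\partial_1^2\phi\le-c/r$. The jumps there are $+1$ and $-1$, respectively. Hence
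$$
\Phi_F(\one_\cE)\ge cr^{d-1}.
$$
Rescaling $Q$ to the unit cube removes the factor $R$ from $F$ and divides $\Phi_F$ by $R^{d-1}$. So Lemma~\ref{lem:thin} gives
$$
|\Phi_F(h)-\Phi_F(\one_\cE)|\le\ell^Cr^{d-1}r^{1/4}.
$$
Let $U=\bigcup_{n=0}^\ell(Q-n\omega)$. By additivity and translation invariance, $\Phi_F(h)=\Phi_F(\one_U\tilde\xi)$. By \eqref{eq:support}, $\xi_\ell$ vanishes outside $U$. So $\one_U\tilde\xi=\tilde\xi$ outside a set of measure $C\exp(-\ell^\sigma)$. Lemma~\ref{lem:thin} and \eqref{eq:cont} now give
$$
|\Phi_F(\xi_E)-\Phi_F(h)|\le\ell^C\exp(-c\ell^\sigma)\le r^d .
$$
Thus $\Phi_F(\xi_E)>0$ for all small $r$, and $E\in\cS$ by Proposition~\ref{prop:criterion}.
\end{proof}

\begin{proof}[Proof of Theorem M]
Shifting $x_j$ by $1/2$ changes the sign of $\lambda_j$. So we may assume that all $\lambda_j<0$. By Herman's bound, Theorem E applies. Conjugation by $(-1)^n$, combined with the shift of $x$ by $(\frac12,\dots,\frac12)$, shows that $\cS=-\cS$.
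\end{proof}

\begin{proof}[Proof of Theorem L]
(a) Let $E\in\cK$. We first find a functional with $\Phi_F(\one_{\{V<E\}})\ne0$. The regular points of $\{V=E\}$ without an opposite point form a set of positive area. Choose the coordinate $t$ so that $\partial_tV\ne0$ on a part of this set of positive area. Choose the origin so that $V(\cdot,0)\not\equiv E$. We claim that
\begin{equation}\label{eq:boundary}
\Phi_F(\one_{\{V<E\}})=-\int\sum_{t:\,V(y,t)=E}\sgn(\partial_tV(y,t))\,F(J\phi(y))\,dy,
\end{equation}
where $\phi$ parametrizes the level set near $(y,t)$.

We use standard properties of subanalytic sets \cite{BieMil88}. For almost every $y$, the number of terms in the sum is bounded by a constant. The function
$$
m(y)=\min\Bigl(|V(y,0)-E|,\ \min_t\bigl(|V(y,t)-E|+|\partial_tV(y,t)|\bigr)\Bigr)
$$
is continuous and subanalytic. Its zero set is null, by Sard's theorem and because the critical points in $\{V=E\}$ form a set of dimension at most $d-2$. Hence $\mes\{m\le s\}\le Cs^c$.

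Let $P_n$ approximate $V$ as in Proposition~\ref{prop:analytic}. If $m(y)>e^{-n}$ and $n$ is large, the zeros of $P_n(y,\cdot)-E$ correspond one-to-one to those of $V(y,\cdot)-E$. The signs of the derivatives agree, and the jets agree up to $e^{Cn-n^2}$. The remaining $y$ contribute $O(n^2e^{-cn})$, both to $\Phi_F(\one_{\{P_n<E\}})$ and to the right side of \eqref{eq:boundary}. Letting $n\to\infty$ proves \eqref{eq:boundary}.

Let $\nu^\pm$ be the image of the measure $dy$ on $\{V=E,\ \pm\partial_tV>0\}$ under the map that sends a point to the full jet $(\partial^\beta\phi)_{|\beta|\ge1}$. If \eqref{eq:boundary} vanishes for all $k$ and $F$, then $\nu^+=\nu^-$. In that case almost every point with $\partial_tV\ne0$ has the same full jet as some point where $\partial_tV$ has the other sign. By analyticity, two such points are opposite. This contradicts the choice of $t$, so the required $F$ exists.

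By \eqref{eq:cont} and Proposition~\ref{prop:analytic}, $\Phi_F(\one_{\{V<E\}})$ is continuous in $E$. By compactness there are $c>0$ and finitely many functionals such that, for each $E\in\cK$, one of them satisfies $|\Phi_F(\one_{\{V<E\}})|\ge c$. For each of these functionals, \eqref{eq:large} and \eqref{eq:cont} give
$$
\Phi_F(\xi_{\lambda E})-\Phi_F(\one_{\{V<E\}})\to0\quad\text{as }\lambda\to\infty,
$$
uniformly in $E$. Proposition~\ref{prop:criterion} completes the proof of (a).

\smallskip
(b) View $V$ as a Laurent polynomial in the variables $e(x_j)$. Write $V=p\circ U$, where $p$ is a rational function of one variable and $U$ is an indecomposable rational function over $\C$. By the Bertini--Krull theorem \cite[Ch.~3]{Sch00}, the numerator of $U-u$ is irreducible for all but finitely many $u\in\C$.

After a M\"obius transformation, $\infty$ is a pole of $p$. Then $U$ is a Laurent polynomial, since $V$ is. If $p$ had another pole $u_0$, then $U-u_0$ would be a monomial, and $V$ would not be genuinely multi-frequency. So $p$ is a polynomial. We normalize $\hat U(0)=0$.

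Discard finitely many $E$, including the critical values of $V$. For the remaining $E$, the irreducible factors of $V-E$ are the Laurent polynomials $U-u$ with $p(u)=E$, and each such $u$ is non-zero. All factors have the same Newton polytope. It is symmetric about $0$, because that of $V-E$ is. So the support of $\hat U$ contains a pair $\pm k\neq0$.

Suppose that $x$ and $x+z$ are opposite points of $\{V=E\}$. Then $V(\cdot+z)\not\equiv V$. The functions $V-E$ and $V(\cdot+z)-E$ vanish on a common piece of real hypersurface, so they have a common irreducible factor. Thus $U(\cdot+z)-u'$ is a monomial multiple of $U-u$, for some $u,u'$ with $p(u)=p(u')=E$. These two functions have the same Fourier support, so the monomial is a constant $\zeta$. Hence
$$
U(\cdot+z)=\zeta U,\qquad u'=\zeta u,\qquad \zeta=e(k\cdot z)=e(-k\cdot z)=\pm1 .
$$
Since $V(\cdot+z)\not\equiv V$, we must have $\zeta=-1$, and $p$ is not even. Then $p(u)=p(-u)$ leaves only finitely many possibilities for $u$, and hence for $E$.

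\smallskip
(c) If $V$ is genuinely multi-frequency, then $\cS$ contains an interval for large $\lambda$, by (a) and (b). Otherwise $V(x)=v(k\cdot x)$ for some $k\in\Z^d\setminus\{0\}$, and the number $k\cdot\omega$ is Diophantine. For large $\lambda$ we have $L>0$ at all energies. By \cite[Thm.~1.1]{HanSchYan26}, a one-frequency analytic operator with Diophantine frequency and $L>0$ on its spectrum has Cantor spectrum.
\end{proof}

\end{document}
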